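\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\we}{\mathsf{e}}
\newcommand{\wj}{\mathsf{j}}
\newcommand{\wde}{\mathsf{d}}
\newcommand{\wg}{\mathsf{g}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\hh}{\mathrm{hh}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bl}{\bar\lambda}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
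\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Global decay for the 3d rotating Euler equations at optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uniform rotation is known to stabilize small, localized and very smooth solutions of the incompressible Euler equations in $\R^3$. We determine how much smoothness and localization are needed for decay at the linear rate. If $\frac{7}{2s}+\frac1\sigma<1$, then small data in $H^s\cap L^2(|x|^{2\sigma}dx)$ generate global solutions, which decay like $t^{-1}$ in the Lipschitz norm and scatter. No symmetry and no further regularity along vector fields is assumed. In particular, $s>7/2$ is enough for compactly supported data. Outside this range of exponents the decay estimate is false.

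The proof divides the nonlinearity by the difference of the group velocities. It avoids a loss of derivatives through a bilinear estimate on frequency dependent time intervals.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns an ideal incompressible fluid that fills $\R^3$ and rotates uniformly about the axis $\vec e_3$. In the rotating frame, and in suitable units, its velocity $u$ obeys the Euler--Coriolis equations
\begin{equation}\label{eq:EC}
\begin{cases}
\partial_tu+u\cdot\nabla u+\vec e_3\times u+\nabla\pi=0,\\
\dv u=0,\qquad u(0)=u_0.
\end{cases}
\end{equation}
We write $\PP$ for the Leray projector and $e^{tL}$, $L=-\PP(\vec e_3\times\cdot)$, for the linearized flow. The data are measured in the norm
\[
\norm{u_0}_X:=\norm{u_0}_{H^s}+\norm{|x|^\sigma u_0}_{L^2}.
\]

\begin{theorem}\label{thm:main}
Let $s,\sigma\in(0,\infty)$ satisfy
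\begin{equation}\label{eq:range}
\frac{7}{2s}+\frac1\sigma<1.
\end{equation}
There exist $\eps_0,C>0$ such that for every divergence free $u_0$ with $\norm{u_0}_X\le\eps\le\eps_0$, the system \eqref{eq:EC} has a unique global solution $u\in C([0,\infty);H^s)$. It satisfies
\begin{equation}\label{eq:decay}
\norm{u(t)}_{L^\infty}+\norm{\nabla u(t)}_{L^\infty}\le C\eps\ip t^{-1}
\end{equation}
and $\norm{u(t)}_{H^s}\le C\eps\ip t^{C\eps}$. Moreover, there is a divergence free $u_\infty\in L^2$ with
\begin{equation}\label{eq:scat}
\norm{u(t)-e^{tL}u_\infty}_{L^2}\le C\eps^2\ip t^{-1+C\eps}.
\end{equation}
\end{theorem}

The range \eqref{eq:range} cannot be enlarged, not even by its boundary. In the next statement we allow $\sigma=\infty$, in which case $X$ consists of the $H^s$ fields supported in the unit ball, with the $H^s$ norm.

\begin{theorem}\label{thm:sharp}
Let $s>5/2$, $0<\sigma\le\infty$ and $\frac7{2s}+\frac1\sigma\ge1$. For all $C,\eps_0>0$ there is a divergence free $u_0\in C_c^\infty$ with $\norm{u_0}_X\le\eps_0$ whose solution satisfies
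\[
\norm{\nabla u(t)}_{L^\infty}>C\norm{u_0}_X\ip t^{-1}
\]
at some time $t$ within its lifespan. If $\frac7{2s}+\frac1\sigma>1$, then $u_0$ can be taken axisymmetric.
\end{theorem}

Let us place these statements in context.
\begin{enumerate}[leftmargin=*]
\item Guo, Huang, Pausader and Widmayer \cite{GHPW} proved that small, localized, \emph{axisymmetric} data in $H^{N_0}$ give solutions up to time $\eps^{-\mathcal M}$, with $N_0$ depending on $\mathcal M$. Guo, Pausader and Widmayer \cite{GPW} then obtained global axisymmetric solutions. The closest earlier result is that of Ren and Tian \cite{RT}, who removed the symmetry. They assume that
\[
\norm{u_0}_{H^{M_1}}+\sum_{a+b\le M_2}\norm{S^a\Omega^bu_0}_{L^2}+\norm{|x|^{1+\beta_0}u_0}_{L^2}
\]
is small, where $S,\Omega$ are the scaling and rotation fields. Their exponents, which they did not try to optimize, are $M_1=M_2=10^6$ and $\beta_0=10^{-2}$. Theorem \ref{thm:main} contains this result, dispenses with the sum, and reaches the whole admissible range of $(s,\sigma)$.

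\item For compactly supported data the condition is $s>7/2$, one derivative above the threshold of the local theory. At the other end of the range, every $\sigma>1$ is allowed once $s$ is large.

\item There is a version for large data and fast rotation. Replace $\vec e_3$ by $\varpi\vec e_3$ in \eqref{eq:EC}. The rescaling $\varpi^{-1}u(\varpi^{-1}t,x)$ shows that every divergence free $u_0\in X$ has a global solution as soon as $\varpi\ge\norm{u_0}_X/\eps_0$. Without localization, Strichartz estimates give long but finite existence times \cite{Dut,KLT}.

\item The obstruction behind Theorem \ref{thm:sharp} is a horizontal pancake of thickness $\lambda^{-1}$ and radius $R$, which oscillates without dispersing until time $(\lambda R)^2$. That theorem concerns the estimate \eqref{eq:decay}. We make no claim about blow-up outside the range \eqref{eq:range}.
\end{enumerate}

\subsection{The method}
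We use normal forms \cite{Sha} and space-time resonances \cite{GMS,GNT}. The linear waves have dispersion relations $\omega=\pm\Lambda$, where $\Lambda(\xi)=\xi_3/|\xi|$, and group velocities $v=\nabla\omega$. Our weighted quantity is $Ju$, with $J=x+tv(D)$.

\subsubsection*{Linear Decay}
The Hessian of $\Lambda$ has rank at least two everywhere. This gives decay at rate $t^{-1}$ in a Morrey norm. The estimate is strong enough to bound $\nabla u$, up to a small loss in time, when $Ju\in H^{7/2+}$. Duhamel's formula then removes the loss.

\subsubsection*{Nonlinear Analysis}
In helical variables \cite{Wal,LLZ} the nonlinearity carries the factor $k_1-k_2$, the difference of the eigenvalues of $\curl$ on the two inputs. Ren and Tian \cite{RT} discovered that this factor vanishes on the resonant set of horizontal frequencies; see also \cite{PW}. We use that $k=(v\cdot\vec e_3)/|v|^2$ is a function of the group velocity alone. Modulo a normal form, the whole nonlinearity is therefore a smooth multiple of $v_1-v_2$.

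The main task is to propagate $Ju$ with only $7/2+$ derivatives. The difficult terms are low--high interactions in which $J$ falls on the low frequency. We treat them in three steps.
\begin{enumerate}
\item We cut time into frequency dependent intervals, as in \cite{BC,Tat}. On each of them the low frequency factor behaves like a free wave.
\item On these intervals we freeze the profile of the high frequency factor. We then apply a bilinear $L^2$ estimate that combines transversality, in the spirit of \cite{Bou}, with time decay.
\item When $s\le11/2$, one resonance between opposite helicities remains out of reach. There we integrate by parts along the scaling field, an idea taken from \cite{GHPW}, and propagate $Su$ together with $u$.
\end{enumerate}

\subsection{Notation}
We write $\xi_\h=(\xi_1,\xi_2)$, $D=-i\nabla$ and $\norm\cdot_r=\norm\cdot_{L^r(\R^3)}$. Implicit constants may depend on $s$ and $\sigma$.

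\subsubsection{Localizations}
The letters $\lambda,\mu,\nu$ denote elements of $2^{\mathbb Z}$, and
\[
\lambda_+=\max\{\lambda,1\},\qquad\lambda_-=\min\{\lambda,1\},\qquad\bl=\max\{\lambda,\lambda^{-1}\}.
\]
The Littlewood--Paley pieces $f_\lambda=P_\lambda f$ are defined by real radial symbols supported in $\lambda/2\le|\xi|\le2\lambda$. A function \emph{has frequency $\lambda$} if its spectrum lies in $\lambda/32\le|\xi|\le32\lambda$. We let $\widetilde P_\lambda$ be a similar multiplier that equals one on this annulus.

\subsubsection{Multipliers}
For a symbol $\m$, whose values may be bilinear maps, we set
\[
\widehat{B_\m(f,g)}(\xi)=(2\pi)^{-3}\int\m(\eta,\zeta)[\hat f(\eta),\hat g(\zeta)]\,d\eta,\qquad\xi=\eta+\zeta.
\]
Fix a large absolute constant $C_0\in2^{\mathbb N}$. We use two types of symbols, and write $\m\in\Sy(A)$ in either case.
\begin{itemize}[leftmargin=*]
\item \emph{Low--high.} Here $\mu\le\lambda/C_0$, the support lies in $\{\mu/4\le|\eta|\le4\mu,\ \lambda/16\le|\zeta|\le16\lambda\}$, and $|\partial_\eta^\alpha\partial_\zeta^\beta\m|\lesssim_{\alpha,\beta}A\mu^{-|\alpha|}\lambda^{-|\beta|}$.
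\item \emph{High--high.} Here $\mu\gtrsim\lambda$, the support lies in $\{|\eta|\sim|\zeta|\sim\mu,\ \lambda/2\le|\xi|\le2\lambda\}$, and in the variables $(\xi,\zeta)$ we have $|\partial_\xi^\alpha\partial_\zeta^\beta\m|\lesssim_{\alpha,\beta}A\lambda^{-|\alpha|}\mu^{-|\beta|}$.
\end{itemize}
For both types, with derivatives taken in the variables $(\eta,\zeta)$,
\begin{equation}\label{eq:symder}
\nabla_\zeta\m\in\Sy(A/\lambda),\qquad(\nabla_\eta-\nabla_\zeta)\m\in\Sy(A/\mu).
\end{equation}
Fourier inversion gives
\begin{equation}\label{eq:kernel}
B_\m(f,g)=\widetilde P_\lambda B_\m(f,g)=\iint\mathcal K(x',x'')[f(\cdot-x'),g(\cdot-x'')]\,dx'dx'',\qquad\norm{\ip{\lambda x''}^{\sigma+1}\mathcal K}_{L^1}\lesssim A.
\end{equation}
Thus every translation invariant product estimate holds for $B_\m$, with a factor $A$.

\section{Structure of the Equations and Helical Unknowns}

\subsection{Helical components and vector fields}
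Let $\Pi_\pm=\frac12(\PP\pm|\nabla|^{-1}\curl)$, so that $\curl\Pi_\pm=\pm|\nabla|\Pi_\pm$. On divergence free fields $\curl L=\partial_3$, and hence $L\Pi_\pm=\pm i\Lambda(D)\Pi_\pm$. We identify a divergence free field $y$ with the pair $(\Pi_+y,\Pi_-y)$. The norm of a pair is the sum of the norms of its components. On the component with sign $\iota$ we put
\[
k=\iota|\xi|,\qquad\omega=\frac{\xi_3}{k},\qquad v=\nabla\omega=\frac{\vec e_3}{k}-\frac{\xi_3\,\xi}{k^3}.
\]
Then $v$ is even in $\xi$, and
\begin{equation}\label{eq:v}
\xi\cdot v=0,\qquad|v|^2=\frac{1-\omega^2}{k^2},\qquad v\cdot\vec e_3=k|v|^2.
\end{equation}
The operators
\[
\D=\partial_t-i\omega(D),\qquad J=e^{it\omega(D)}xe^{-it\omega(D)}=x+tv(D)
\]
act componentwise on pairs of $\mathbb C^3$ valued functions, and they commute.

The system \eqref{eq:EC} reads $\D u=Q(u,u)$, where
\begin{equation}\label{eq:Q}
Q(p,q)=-\tfrac12\PP\dv(p\otimes q+q\otimes p)=\tfrac12\PP(p\times\curl q+q\times\curl p).
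\end{equation}
It is invariant under $u\mapsto h^{-1}u(t,hx)$. Hence $Su=x\cdot\nabla u-u$ is divergence free and solves $\D Su=Q(u,Su)+Q(Su,u)$. We call the pair $(p,q)=(u,u)$ \emph{admissible} for $y=u$, and the pairs $(u,Su)$, $(Su,u)$ admissible for $y=Su$.

\subsection{The nonlinearity}
In a bilinear term, the indices $0,1,2$ on $\iota,k,\omega,v$ refer to the output $\xi$ and the inputs $\eta,\zeta$, respectively. The phase is $\Phi=\omega_0-\omega_1-\omega_2$. We leave the signs out of the notation.

\begin{lemma}\label{lem:terms}
Let $y\in\{u,Su\}$. Each component of $\D y_\lambda$ is a sum, over $\mu$, of boundedly many terms $B_\m(p_\mu,q_\nu)$ with $(p,q)$ admissible. They are of three kinds.
\begin{itemize}
\item[(T)] The low--high transport terms $-p_\mu\cdot\nabla q_\lambda$, $\mu\le\lambda/C_0$. Here $\nu=\lambda$, $\iota_0=\iota_2$ and $\m\in\Sy(\lambda)$.
\item[(R)] Low--high remainders, with $\lambda/4\le\nu\le4\lambda$ and $\m\in\Sy(\mu)$.
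\item[(H)] High--high terms, with $\nu\sim\mu$ and $\m\in\Sy(\lambda)$. Here also $\m=(k_1-k_2)\m'$ with $\m'\in\Sy(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $Q$ is symmetric, $\D y_\lambda$ is the sum over the admissible pairs of
\[
2\sum_{\mu\le\lambda/C_0}P_\lambda Q(p_\mu,q)+\sum_{\mu,\nu>\lambda/C_0}P_\lambda Q(p_\mu,q_\nu).
\]
With $P=P_\lambda\Pi_\pm$ we have $2PQ(p_\mu,q)=-p_\mu\cdot\nabla Pq-[P,p_\mu\cdot\nabla]q-P(q\cdot\nabla p_\mu)$. This gives (T) and (R). In the second sum only $\mu\sim\nu$ contribute, and the two formulas in \eqref{eq:Q} give the two properties in (H).
\end{proof}

We write $\sum$ for the sum over all these terms, $\sum_\lh$ for the sum over (T) and (R), and $\sum_\hh$ for the sum over (H). We will use three identities:
\begin{align}
B_{\Phi\m}(f,g)&=i\D B_\m(f,g)-iB_\m(\D f,g)-iB_\m(f,\D g),\label{eq:id1}\\
JB_\m(f,g)&=B_\m(f,Jg)+iB_{\nabla_\zeta\m}(f,g)+tB_{(v_0-v_2)\m}(f,g),\label{eq:id2}\\
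tB_{(v_1-v_2)\m}(f,g)&=B_\m(Jf,g)-B_\m(f,Jg)+iB_{(\nabla_\eta-\nabla_\zeta)\m}(f,g).\label{eq:id3}
\end{align}
The first two are the Leibniz rule on the Fourier side, where $J=i\nabla_\xi+tv$. The third follows by comparing \eqref{eq:id2} with its counterpart in which $J$ falls on $f$.

\section{Norms and Outline of the Proof}\label{sec:norms}

\subsection{Parameters and weights}
Assume \eqref{eq:range}, so that $s>7/2$ and $\sigma>1$. Fix $\delta\in(0,\frac1{10})$ so small that
\[
b:=\tfrac72+\delta,\qquad\theta:=s-b
\]
satisfy $\theta\ge s/\sigma$, and also $\theta>2$ if $s>11/2$. Our set of unknowns is
\[
\Y=\{u\}\quad\text{if }s>\tfrac{11}2,\qquad\Y=\{u,Su\}\quad\text{if }s\le\tfrac{11}2.
\]
In the second case $\theta<2$ and $\sigma>2$. We put $a_u=0$ and $a_{Su}=1+\theta$, so that $a_y<3$ for all $y\in\Y$. Next we choose $\kappa>0$ with $2\kappa\le\min\{\delta,\theta\}$, and with $2\kappa\le\theta-2$ if $s>11/2$. Finally, we set $K=500+4s$ and $\gamma=\kappa/(4K)$.

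For $y\in\Y$ we define the weights
\begin{align*}
\we_y(\lambda)&=\lambda_-^{1/2}\lambda_+^{a_y-s},&\wj_y(\lambda)&=\lambda_-^{-1/2}\lambda_+^{a_y-b},\\
\wg_y(\lambda)&=(\we_y\wj_y)^{1/2}=\lambda_+^{a_y-b-\theta/2},&\wde_y(\lambda)&=\lambda^{5/2}\bl^\kappa\wj_y=\lambda_-^{2-\kappa}\lambda_+^{a_y-1-\delta+\kappa}.
\end{align*}
A weight without an argument is evaluated at $\lambda$. For an admissible pair we have $a_y=a_p+a_q$. Hence each weight of $y$ is $\lambda_+^{a_p}$ times the same weight of $q$. From the definitions, and by summing geometric series,
\begin{gather}
\lambda_+^\theta\we_y\le\wj_y,\qquad\lambda_+^{1+\theta}\we_y=\lambda\wj_y\le\lambda^{1/2},\label{eq:W1}\\
\sum_{\mu\le\lambda}\mu_+\wde_p(\mu)\lesssim\lambda_+^{a_p},\qquad\sum_{\mu\le\lambda}\wde_{Su}(\mu)\lesssim\lambda_+^\theta,\label{eq:W2}\\
\sum_{\mu\gtrsim\lambda}\mu^{-1}\wde_p(\mu)\wde_q(\mu)\lesssim\lambda_+^{a_y-3-2\delta+2\kappa}\le\lambda^{1/2}\wj_y.\label{eq:W3}
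\end{gather}

\subsection{Norms}
We measure decay in the Morrey norm
\[
\norm f_M:=\sup_{x_0\in\R^3,\,r>0}r^{-1}\norm f_{L^2(B(x_0,r))}\lesssim\norm f_6.
\]
Splitting space into cubes of side $1/\lambda$ and using the Cauchy--Schwarz inequality on each, we get
\begin{equation}\label{eq:Morrey}
\norm{\widetilde P_\lambda f}_\infty\lesssim\lambda^{1/2}\norm f_M,\qquad
\norm{\widetilde P_\lambda(fg)}_2\lesssim\lambda^{1/2}\norm f_2\norm g_M,\qquad
\norm{\widetilde P_\lambda(fg)}_\infty\lesssim\lambda\norm f_M\norm g_M.
\end{equation}
The bootstrap quantities are
\[
E(t)=\sup_{y\in\Y,\,\lambda}\Big(\frac{\norm{y_\lambda(t)}_2}{\we_y(\lambda)}+\frac{\norm{Jy_\lambda(t)}_2}{\wj_y(\lambda)}\Big),\qquad
N(t)=\ip t\sup_{y\in\Y,\,\lambda}\frac{\lambda^{1/2}\norm{y_\lambda(t)}_M}{\wde_y(\lambda)}.
\]
By \eqref{eq:Morrey} and \eqref{eq:W2},
\begin{equation}\label{eq:Linf}
\norm{y_\lambda}_\infty\lesssim N\ip t^{-1}\wde_y,\qquad\norm u_{W^{1,\infty}}\lesssim\sum_\mu\mu_+\norm{u_\mu}_\infty\lesssim N\ip t^{-1}.
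\end{equation}
Bernstein's inequality and \eqref{eq:W1} give
\begin{equation}\label{eq:tails}
\lambda^{1/2}\norm{y_\lambda}_M\lesssim\lambda^{3/2}\norm{y_\lambda}_2\le E\,\bl^{-\kappa}\wde_y.
\end{equation}
The \emph{profiles} are $f^y_\lambda=e^{-it\omega(D)}y_\lambda$, so that $\norm{xf_\lambda^y}_2=\norm{Jy_\lambda}_2$. We also need the auxiliary norms
\[
w_n(t)=\sup_\lambda\lambda_-^{-1/2}\lambda_+^n\norm{\ip{\lambda_-x}^\sigma u_\lambda(t)}_2,\qquad n\ge0.
\]
Since $x\cdot\nabla$ commutes with $\Pi_\pm$, there is a multiplier $P'_\lambda$ of the same type as $P_\lambda$ with
\begin{equation}\label{eq:Scomm}
(Su)_\lambda=x\cdot\nabla u_\lambda+P'_\lambda u.
\end{equation}

\begin{lemma}\label{lem:data}
We have $E(0)+N(0)+w_0(0)\lesssim\norm{u_0}_X$.
\end{lemma}

\begin{proof}
Normalize $\norm{u_0}_X=1$. For $\lambda\ge1$ and $0\le m\le\sigma$, H\"older's inequality gives
\[
\norm{\ip x^mu_\lambda(0)}_2\lesssim\lambda^{-s(1-m/\sigma)}\le\lambda^{-s+m\theta}.
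\]
For $\lambda\le1$ we split $u_0$ at $|x|=1/\lambda$. The inner part has $L^1$ norm $O(\lambda^{-1/2})$. The outer part, multiplied by $\ip{\lambda x}^\sigma$, has $L^2$ norm $O(\lambda^\sigma)$. Hence $\norm{\ip{\lambda x}^\sigma u_\lambda(0)}_2\lesssim\lambda$. The lemma follows from these bounds, \eqref{eq:Scomm} and \eqref{eq:tails}.
\end{proof}

We use the standard local theory, which is not affected by the skew-adjoint Coriolis term \cite{KP,KLT}. For $m>5/2$, data in $H^m$ have a unique maximal solution in $C_tH^m$. It satisfies $\frac d{dt}\norm u_{H^m}\lesssim\norm{\nabla u}_\infty\norm u_{H^m}$, and it continues as long as $\int\norm{\nabla u}_\infty dt$ is finite. We call a solution \emph{regular} if $u_0\in X$ has bounded spectrum. A regular solution lies in every $H^m$. By Lemma \ref{lem:weights} below, all $w_n$ are then locally bounded in time, and hence so is $E$. The functions $t\mapsto y_\lambda(t)\in L^2$ are continuous, so $N$ is continuous by \eqref{eq:tails}.

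\begin{theorem}\label{thm:boot}
There is $C_1\ge1$ such that the following holds for all small $\eps$, with $\eps_1:=C_1\eps$. Let $u$ be a regular solution with $\norm{u_0}_X\le\eps$, and suppose that
\begin{equation}\label{eq:BA}
N(t)\le\eps_1\qquad\text{for }0\le t\le T_*.
\end{equation}
Then, on the same interval,
\begin{align}
E(t)&\lesssim\eps\ip t^{C\eps_1},\label{eq:B1}\\
N(t)&\le\eps_1/2.\label{eq:B2}
\end{align}
\end{theorem}

We prove \eqref{eq:B1} in Section \ref{sec:J} and \eqref{eq:B2} in Section \ref{sec:recover}. Sections \ref{sec:lin}--\ref{sec:NF} supply the tools. In all these sections the constants are independent of $C_1$.

\subsection{Proof of Theorem \ref{thm:main}}
Suppose first that $u$ is regular. Lemma \ref{lem:data}, Theorem \ref{thm:boot} and continuity give $N\le\eps_1$ throughout its lifespan. By \eqref{eq:Linf}, the solution is global and satisfies \eqref{eq:decay} and the $H^s$ bound. Summing \eqref{eq:incr} below over $\lambda$, we obtain
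\begin{equation}\label{eq:Cauchy}
\norm{e^{-tL}u(t)-e^{-t'L}u(t')}_2\lesssim\eps^2T^{-1+C\eps},\qquad1\le T\le t\le t'\le2T.
\end{equation}
Together with the bound $\norm{\D u}_2\lesssim\eps^2$ on $[0,1]$, this yields \eqref{eq:scat}.

For general data we apply this to $P_{\le2^n}u_0$, whose $X$ norms are $O(\eps)$. The usual $L^2$ estimate for differences shows that these solutions converge to $u$ in $L^2$, locally uniformly in its lifespan. Hence $u$ satisfies \eqref{eq:decay}, is global, and inherits \eqref{eq:Cauchy}.\qed

\begin{remark}
The inequality $\theta\ge s/\sigma$ is used only in Lemma \ref{lem:data}. The proof therefore also applies if $\ip x^\sigma u_0$ is small in $H^s$ for some $s\in(7/2,11/2]$ and $\sigma>2$. We do not know whether $\sigma>1$ suffices in this other scale of spaces when $s$ is close to $7/2$.
\end{remark}

\section{Linear Decay}\label{sec:lin}

Let $\varrho=|\xi_\h|$. In the cylindrical frame the Hessian of $\Lambda$ is block diagonal. Its angular eigenvalue is $-\xi_3|\xi|^{-3}$. Its $(\varrho,\xi_3)$ block has determinant $-\varrho^2|\xi|^{-6}$, and $\partial_\varrho^2\Lambda=\xi_3(2\varrho^2-\xi_3^2)|\xi|^{-5}$. Consequently,
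\begin{equation}\label{eq:Hess}
\begin{gathered}
\det\nabla^2\Lambda=\Lambda(1-\Lambda^2)|\xi|^{-6},\qquad\operatorname{rank}\nabla^2\Lambda\ge2,\qquad\nabla_\h^2\Lambda\text{ is definite if }\Lambda^2>\tfrac23,\\
\nabla^2\Lambda=-\Lambda|\xi|^{-2}\operatorname{diag}(1,1,0)\quad\text{if }\xi_\h=0.
\end{gathered}
\end{equation}
For a unit vector $n$, the restriction of a symmetric matrix $H$ to $n^\perp$ has determinant $n\cdot\operatorname{adj}(H)n$. So for each $\xi\ne0$, the restriction of $\nabla^2\Lambda(\xi)$ to $n^\perp$ is nondegenerate for an open dense set of $n$.

We use stationary phase in the form of \cite[Theorem 1]{ABZ}. Let $a$ be smooth and supported in a fixed ball of $\R^d$. Suppose that near its support $|\det\nabla^2\phi|\ge h$, and that the derivatives of $\phi$ of orders $2$ to $d+2$ are bounded there. Then
\begin{equation}\label{eq:ABZ}
\Big|\int e^{it\phi}a\,d\xi\Big|\lesssim h^{-d-1}\norm a_{C^{d+1}}\,t^{-d/2},\qquad t\ge1.
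\end{equation}
Define the mixed norms, with the inner norm taken along $n$,
\[
\norm f_Z=\sup_{|n|=1}\norm f_{L^1_{n^\perp}L^2_n},\qquad\norm f_Y=\sup_{|n|=1}\norm f_{L^2_{n^\perp}L^\infty_n}.
\]
They satisfy $\norm{fg}_Z\le\norm f_2\norm g_Y$.

\begin{proposition}\label{prop:lin}
Let $f$ have frequency $\lambda$. Then for $t\in\R$ and every bounded interval $I$,
\begin{align}
\norm{e^{it\Lambda}f}_M&\lesssim\lambda^2\ip t^{-1}\norm f_Z,\label{eq:disp}\\
\norm{e^{it\Lambda}f}_{L^2(I;L^\infty)}&\lesssim\lambda^{3/2}\log^{1/2}(2+|I|)\norm f_2,\label{eq:Str}\\
\norm{e^{it\Lambda}f}_Y&\lesssim\lambda^{1/2}\ip t^{-1/60}\norm{\ip{\lambda x}f}_2.\label{eq:Ydecay}
\end{align}
\end{proposition}

\begin{proof}
By scaling we take $\lambda=1$. Cover the annulus by finitely many balls, on each of which the restriction of $\nabla^2\Lambda$ to some plane $n^\perp$ is nondegenerate. Let $\Theta$ be a cutoff to one of these balls, and take the Fourier transform along $n$. For fixed $\xi\cdot n$, the operator $e^{it\Lambda}\Theta(D)$ is a convolution on $n^\perp$ whose kernel is $O(\ip t^{-1})$, by \eqref{eq:ABZ} with $d=2$. Minkowski's inequality and Plancherel's theorem give
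\[
\norm{e^{it\Lambda}\Theta(D)f}_{L^\infty_{n^\perp}L^2_n}\lesssim\ip t^{-1}\norm f_{L^1_{n^\perp}L^2_n}.
\]
The left side controls the $M$ norm, which proves \eqref{eq:disp}. The same kernel bound gives $\norm{e^{it\Lambda}\widetilde P_1^2}_{L^1\to L^\infty}\lesssim\ip t^{-1}$. Then \eqref{eq:Str} follows from the $TT^*$ argument and Young's inequality.

For \eqref{eq:Ydecay}, note that $\norm{\widetilde P_1g}_Y\lesssim\norm g_2$ by Bernstein's inequality along $n$. We may thus assume $|t|\ge1$, and we normalize $\norm{\ip xf}_2=1$. Put $h=|t|^{-1/20}$ and $\chi_h=\chi(\Lambda(1-\Lambda^2)/h)$, where $\chi\in C_c^\infty(\R)$ equals one near $0$. The support of $\chi_h$ meets the annulus in a set of measure $O(h)$. By Sobolev embedding,
\[
\norm{\chi_h(D)f}_2\lesssim h^{1/3}\norm{\hat f}_6\lesssim h^{1/3}.
\]
Let $\mathcal K_t$ be the kernel of $(1-\chi_h(D))\widetilde P_1e^{it\Lambda}$. We use \eqref{eq:ABZ} with $d=3$ for $|x|\lesssim|t|$, and four integrations by parts for $|x|\gg|t|$. This gives $|\mathcal K_t(x)|\lesssim h^{-8}|t|^{-3/2}\ip{x/t}^{-4}$, so $\norm{\mathcal K_t}_Y\lesssim h^{-8}|t|^{-1/2}$. Finally, $\norm f_{L^2(|x|>1/h)}\le h$ and $\norm f_{L^1(|x|\le1/h)}\lesssim h^{-1/2}$. Altogether
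\[
\norm{e^{it\Lambda}f}_Y\lesssim h^{1/3}+h+h^{-17/2}|t|^{-1/2}\lesssim|t|^{-1/60}.\qedhere
\]
\end{proof}

\section{Energy Estimates}

Let $\T_\lambda=\D+u_{\le\lambda/C_0}\cdot\nabla$. Since $\T_\lambda-\partial_t$ is skew-adjoint,
\begin{equation}\label{eq:energy}
\norm{F(t)}_2\le[F]_{\lambda,t}:=\norm{F(0)}_2+\int_0^t\norm{\T_\lambda F}_2\,d\tau.
\end{equation}
We write $y^*_\lambda$ for any of the three functions $y_\lambda$, $t\D y_\lambda$ and $\lambda Jy_\lambda$.

\begin{lemma}\label{lem:basic}
Let $y\in\Y$ and $N(t)\le1$. In the sums below, each term of Lemma \ref{lem:terms} may carry its own symbol $\fa$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If all $\fa\in\Sy(\lambda)$, then
\begin{equation}\label{eq:quad}
\sum\norm{B_\fa(p_\mu,q_\nu)}_2\lesssim\frac{NE}{\ip t}\lambda_+\we_y,\qquad\sum\norm{B_\fa(p_\mu,q_\nu)}_\infty\lesssim\frac{N^2}{\ip t^2}\lambda_+\wde_y.
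\end{equation}
In particular, $\D y_\lambda$ obeys these bounds. The factors $\lambda_+$ can be omitted if $\fa\in\Sy(\mu)$ in the low--high terms.
\item We have $\norm{\T_\lambda y_\lambda}_2\lesssim NE\ip t^{-1}\we_y$.
\item We have $\norm{y_\lambda^*}_2\lesssim E\lambda\wj_y$. If all $\fa\in\Sy(\mu)$, then
\begin{equation}\label{eq:hh}
\sum_\hh\big(\norm{B_\fa(p^*_\mu,q_\nu)}_2+\norm{B_\fa(p_\mu,q^*_\nu)}_2\big)\lesssim\frac{NE}{\ip t}\lambda\wj_y.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the low--high terms we put $p_\mu$ in $L^\infty$ and use \eqref{eq:Linf} and \eqref{eq:W2}. In the high--high terms we use \eqref{eq:Morrey}. By \eqref{eq:W1} we have $\we_p(\mu)\le\mu^{-3/2}\mu_+^{-1-\theta}\wde_p(\mu)$. So by \eqref{eq:W3}, the sums that arise in $L^2$ and in $L^\infty$ are
\[
\lambda^{3/2}\sum_{\mu\gtrsim\lambda}\we_p(\mu)\mu^{-1/2}\wde_q(\mu)\lesssim\lambda\lambda_+^{-1-\theta}\wj_y=\we_y,\qquad
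\lambda^2\sum_{\mu\gtrsim\lambda}\mu^{-1}\wde_p(\mu)\wde_q(\mu)\lesssim\wde_y.
\]

(b) The transport terms with $p=u$ are absorbed in $\T_\lambda$. Those with $p=Su$ contribute $NE\ip t^{-1}\lambda\lambda_+^\theta\we_u$ by \eqref{eq:W2}, and $\lambda\lambda_+^\theta\we_u\le\we_{Su}$. The terms (R) and (H) are covered by (a).

(c) The first bound follows from (a) and \eqref{eq:W1}. It gives $\mu\norm{p^*_\mu}_2\lesssim E\mu^{-1/2}\wde_p(\mu)$. Now \eqref{eq:hh} follows from \eqref{eq:Morrey} and \eqref{eq:W3}.
\end{proof}

The next bound is crude, but it keeps the full weight $\sigma$.

\begin{lemma}\label{lem:weights}
For a regular solution on $[0,T]$ and $n\ge0$,
\[
w_n(T)\lesssim_nw_n(0)\ip T^\sigma\exp\Big(C_n\int_0^T\sum_\mu\mu_+\norm{u_\mu}_\infty\,dt\Big).
\]
\end{lemma}

\begin{proof}
For $R\ge1$ let $\phi_\lambda=\min\{\ip{\lambda_-x/\ip T}^\sigma,R\}$ and $\tilde w(t)=\sup_\lambda\lambda_-^{-1/2}\lambda_+^n\norm{\phi_\lambda u_\lambda}_2$. This quantity is bounded on $[0,T]$, because $u\in C_tH^n$ and $\norm{\D u_\lambda}_2\lesssim\lambda\norm u_4^2$. Uniformly in $R$ we have $|\nabla\phi_\lambda|\lesssim\phi_\lambda$, $\phi_\lambda\lesssim\phi_\nu$ for $\nu\gtrsim\lambda$, and
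\[
|\phi_\lambda(x)-\phi_\lambda(x-x'')|\lesssim\ip T^{-1}\ip{\lambda x''}^{\sigma+1}\phi_\lambda(x-x'').
\]
In the equation for $u_\lambda$ we may replace $\omega(D)$ by the self-adjoint operator $\omega(D)\widetilde P_\lambda$. We multiply this equation by $\phi_\lambda$ and estimate in $L^2$. The commutators with the linear part and with the transport are bounded by $(\ip T^{-1}+\norm u_\infty)\norm{\phi_\lambda u_\lambda}_2$. By \eqref{eq:kernel}, a term (R) is bounded by $\mu\norm{u_\mu}_\infty\norm{\phi_\nu u_\nu}_2$, and a term (H) by $\lambda\norm{u_\mu}_\infty\norm{\phi_\nu u_\nu}_2$. In the latter $\lambda\lesssim\lambda_-^{1/2}\mu_+$. Thus
\[
\tilde w(t)\le\tilde w(0)+C_n\int_0^t\Big(\ip T^{-1}+\sum_\mu\mu_+\norm{u_\mu}_\infty\Big)\tilde w\,d\tau.
\]
Apply Gr\"onwall's lemma and let $R\to\infty$.
\end{proof}

\section{On the Geometry of the Phase and the Group Velocities}

We now show that each interaction allows either a normal form or an integration by parts in frequency, with smooth symbols. A related alternative, in terms of $S$ and $\Omega$, is proved in \cite[Section 6]{GHPW}. Let
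\[
\Gamma_\I=\{|\omega_1|\le0.95\},\qquad\Gamma_\II=\{|\omega_1|\ge0.9,\ \tfrac14\le|\omega_2|\le\tfrac34\}.
\]

\begin{proposition}\label{prop:div}
Every symbol in Lemma \ref{lem:terms} can be written as
\begin{equation}\label{eq:div}
\m=\Phi\,\m^\flat+(v_1-v_2)\cdot\m^\sharp.
\end{equation}
Let $\n^\flat,\n^\sharp$ be the products of $\m^\flat,\m^\sharp$ with a component of $v_0-v_2$. In the high--high case,
\[
\m^\flat\in\Sy(\lambda),\qquad\m^\sharp\in\Sy(\mu^2),\qquad\n^\flat\in\Sy(1),\qquad\n^\sharp\in\Sy(\mu^2/\lambda).
\]
In the low--high case,
\[
\m^\flat\in\Sy(\lambda),\qquad\m^\sharp\in\Sy(\lambda\mu),\qquad\n^\flat\in\Sy(\mu/\lambda),\qquad\n^\sharp=\n^\I+\eta\,\n^\II\in\Sy(\mu),
\]
where $\n^\I\in\Sy(\mu^2/\lambda)$ is supported in $\Gamma_\I$, and $\n^\II\in\Sy(1)$ is supported in $\Gamma_\II$.
\end{proposition}

\begin{proof}
Smooth functions of $\omega_0,\omega_1,\omega_2$ preserve the symbol classes. We use them to split $\m$ into pieces supported in the regions below.

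\smallskip
\emph{High--high terms.} Multiplication by $v_0-v_2$ costs $1/\lambda$, so it is enough to construct $\m^\flat$ and $\m^\sharp$. Let $\rho=2-\omega_1^2-\omega_2^2$, and let $c>0$ be a small absolute constant.

\emph{Case 1: $\rho\ge c$.} By \eqref{eq:v} we have $|v_1|^2+|v_2|^2\gtrsim\mu^{-2}$. Since $k_j|v_j|^2=v_j\cdot\vec e_3$,
\[
k_1-k_2=(v_1-v_2)\cdot\frac{2\vec e_3-(k_1+k_2)(v_1+v_2)}{|v_1|^2+|v_2|^2}.
\]
Inserting this in $\m=(k_1-k_2)\m'$ gives $\m^\sharp\in\Sy(\mu^2)$.

\emph{Case 2: $\rho\le2c$ and $|\Phi|\ge1/4$.} We take $\m^\flat=\m/\Phi$.

\emph{Case 3: $\rho\le2c$ and $|\Phi|\le1/2$.} Here $|\omega_1|,|\omega_2|\ge1-2c$. The bound on $\Phi$ forces $\omega_1\omega_2<0$, and then $|\omega_0|\le3/4$. Therefore
\[
|\xi|\lesssim|\xi_\h|\le|\eta_\h|+|\zeta_\h|\le\sqrt{2c}\,(|\eta|+|\zeta|),
\]
and so $|\xi|\lesssim\sqrt c\,|\zeta|$. It follows that $\eta_3\zeta_3<0$, which together with $\omega_1\omega_2<0$ gives $\iota_1=\iota_2$. Since $v$ is even, the last formula in \eqref{eq:Hess} yields
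\[
(v_1-v_2)\cdot\xi=-\iota_2\int_0^1\xi\cdot\nabla^2\Lambda(\zeta-\tau\xi)\xi\,d\tau=\pm|\zeta|^{-2}\big(|\xi_\h|^2+O(\sqrt c)|\xi|^2\big).
\]
This function obeys the bounds of $\Sy(\lambda^2/\mu^2)$, and its modulus is $\gtrsim\lambda^2/\mu^2$. We take $\m^\sharp=\xi\,\m/((v_1-v_2)\cdot\xi)\in\Sy(\mu^2)$.

\smallskip
\emph{Low--high terms.} Let $A=\lambda$ for (T) and $A=\mu$ for (R), so that $\m\in\Sy(A)$. Multiplication by $v_0-v_2$ costs $\mu/(A\lambda)$; for (T) this uses $\iota_0=\iota_2$.

\emph{Case 1: $|\omega_1|\le0.95$.} Here $|v_1\cdot\vec e_3|\gtrsim1/\mu$ and $|v_2|\lesssim1/\lambda$. As $C_0$ is large, we can take $\m^\sharp=\vec e_3\,\m/((v_1-v_2)\cdot\vec e_3)\in\Sy(A\mu)$. This produces $\n^\I$.

\emph{Case 2: $|\omega_1|\ge0.9$ and $|\Phi|\ge1/10$.} We take $\m^\flat=\m/\Phi\in\Sy(A)$.

\emph{Case 3: $|\omega_1|\ge0.9$ and $|\Phi|\le1/5$.} If $\iota_0=\iota_2$, then $\Phi=-\omega_1+O(1/C_0)$, which is impossible. So the term is of kind (R), and $\Phi=-2\omega_2-\omega_1+O(1/C_0)$. This places us in $\Gamma_\II$. There, by \eqref{eq:v},
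\[
|(v_1-v_2)\cdot\eta|=|v_2\cdot\eta|\ge\frac{|\eta|}{|\zeta|}\sqrt{1-\omega_2^2}\Big(|\omega_1|\sqrt{1-\omega_2^2}-|\omega_2|\sqrt{1-\omega_1^2}\Big)\gtrsim\frac\mu\lambda.
\]
We take $\m^\sharp=\eta\,\m/((v_1-v_2)\cdot\eta)$, which is $\eta$ times a symbol in $\Sy(\lambda)$. This produces $\eta\,\n^\II$.
\end{proof}

\section{A Bilinear Estimate}

Given $\lambda$, we set
\[
\norm f_*=\lambda^{-1/2}\norm f_{L^2(|x|\le1/\lambda)}+\sum_{r\in2^{\mathbb Z},\ r>1/\lambda}r^{1/2}\norm f_{L^2(r/2<|x|\le r)}.
\]
Splitting the sum at the optimal radius gives
\begin{equation}\label{eq:interp}
\norm f_*\lesssim\norm f_2^{1/2}\norm{(\lambda^{-1}+|x|)f}_2^{1/2}.
\end{equation}

\begin{proposition}\label{prop:bil}
Let $\fa\in\Sy(1)$ be a low--high symbol supported in $\Gamma_\I$ or in $\Gamma_\II$. Then for $T\ge1$,
\[
\norm{B_\fa(e^{it\omega(D)}g,e^{it\omega(D)}f)}_{L^2([T,2T]\times\R^3)}\lesssim\mu\lambda T^{-1/2}\norm g_2\norm f_*.
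\]
\end{proposition}

\begin{proof}
\emph{Step 1: Reductions.} By scaling we take $\mu=1$, so that $\lambda\ge C_0$. By the triangle inequality we may assume that $f$ is supported in $|x|\le r$, with $r\ge1/\lambda$. Put $h=r\lambda^2/T$.

The point $(\eta,\zeta/\lambda)$ ranges over a compact set that does not depend on $C_0$. We cover this set by finitely many products of small balls, chosen in Step 2, and take cutoffs $\Theta_1,\Theta_2$ to these balls. In \eqref{eq:kernel} both translations can be moved onto $g$. It is therefore enough to prove, for scalar $f$ and $g$, that
\begin{equation}\label{eq:bilgoal}
\norm{GF}^2_{L^2([T,2T]\times\R^3)}\lesssim h\norm\alpha_2^2\norm{\tilde\beta}_2^2,\qquad\hat G=e^{it\omega_1}\alpha,\quad\hat F=e^{it\omega_2}\beta.
\end{equation}
Here $\alpha=\Theta_1\hat g$, $\beta=\Theta_2(\cdot/\lambda)\hat f$ and $\tilde\beta=\sum_{m\le2}r^{-m}|\nabla^m\beta|$. Note that $\norm{\tilde\beta}_2\lesssim\norm f_2$.

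\smallskip
\emph{Step 2: Geometry.} In the case of $\Gamma_\II$ we work in dimension $d=3$. By \eqref{eq:Hess}, on small balls $\nabla^2\omega_2$ is invertible and $\nabla_\h^2\omega_1$ is definite.

In the case of $\Gamma_\I$ we reduce to $d=2$. Since $v_1\ne0$, there is a plane $n^\perp$ on which $\nabla^2\omega_2$ is nondegenerate and onto which $v_1$ has a nonzero projection. We choose coordinates in this plane so that $|\partial_1\omega_1|\gtrsim1$ on a small ball. Apply Minkowski's inequality in $\eta\cdot n$, which ranges over a bounded interval, and then Plancherel's theorem in $x\cdot n$. This reduces \eqref{eq:bilgoal} to the same estimate on $n^\perp$, with $\eta\cdot n$ and $\zeta\cdot n$ as fixed parameters.

For $\vartheta\in\R^d$ let
\[
\Psi=\omega_1(\eta+\vartheta)-\omega_1(\eta)+\omega_2(\zeta-\vartheta)-\omega_2(\zeta),
\]
where all four arguments lie in their respective balls. For fixed $\eta,\zeta$, the admissible $\vartheta$ form a convex set. Since $\nabla^2\omega_2$ is nondegenerate and the balls are small,
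\begin{equation}\label{eq:H1}
|\nabla_\zeta\Psi|\gtrsim|\vartheta|\lambda^{-2},\qquad|\nabla_\zeta^m\Psi|\lesssim|\vartheta|\lambda^{-1-m}\quad(m\ge1).
\end{equation}
Write $\vartheta=(\vartheta',\vartheta_d)$. We claim that, uniformly in $\eta,\zeta,\vartheta_d$,
\begin{equation}\label{eq:H2}
\int T\ip{T\Psi}^{-2}\,d\vartheta'\lesssim1.
\end{equation}
The $\vartheta$ derivatives of $\omega_2(\zeta-\vartheta)$ are $O(1/C_0)$. So for $d=2$ we have $|\partial_{\vartheta_1}\Psi|\gtrsim1$, and \eqref{eq:H2} follows. For $d=3$, one of $\pm\Psi$ is uniformly convex in $\vartheta'\in\R^2$. Use polar coordinates, with radius $\varrho$, about its minimum point on the closed convex domain. Then $|\partial_\varrho\Psi|\gtrsim\varrho$, and \eqref{eq:H2} follows by taking $\Psi$ as the variable on each ray.

\smallskip
\emph{Step 3: Integration by parts.} Let $\psi\in C_c^\infty((\frac12,3))$ with $\psi\ge\mathbf 1_{[1,2]}$. Up to a constant,
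\[
\iint\psi(t/T)|GF|^2dx\,dt=\int\psi(t/T)e^{it\Psi}\alpha(\eta+\vartheta)\overline{\alpha(\eta)}\,\beta(\zeta-\vartheta)\overline{\beta(\zeta)}\,d\zeta\,d\eta\,d\vartheta\,dt.
\]
Where $|\vartheta|\ge h$ we integrate by parts twice in $\zeta$. By \eqref{eq:H1} and $\lambda^{-1}\le r$, this gains $(r\lambda^2/(t|\vartheta|))^2$, with $\tilde\beta$ in place of $|\beta|$. Next we integrate in $t$, which produces a factor $T\ip{T\Psi}^{-2}$. We arrive at the bound
\[
\int\min\{1,h/|\vartheta_d|\}^2\,T\ip{T\Psi}^{-2}\,|\alpha(\eta+\vartheta)|\tilde\beta(\zeta-\vartheta)\cdot|\alpha(\eta)|\tilde\beta(\zeta)\,d\zeta\,d\eta\,d\vartheta.
\]
The kernel is invariant under $(\eta,\zeta,\vartheta)\mapsto(\eta+\vartheta,\zeta-\vartheta,-\vartheta)$. By \eqref{eq:H2}, its integral in $\vartheta$ is $O(h)$. The Cauchy--Schwarz inequality now gives \eqref{eq:bilgoal}.
\end{proof}

\section{Normal Form Estimates for the Profiles}\label{sec:NF}

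Let $t\ge1$ and $y\in\Y$, and put $H_\lambda=i\sum B_{\m^\flat}(p_\mu,q_\nu)$. By \eqref{eq:div}, \eqref{eq:id1} and \eqref{eq:id3},
\begin{equation}\label{eq:NF}
\begin{aligned}
\D(y_\lambda-H_\lambda)={}&-i\sum\big[B_{\m^\flat}(\D p_\mu,q_\nu)+B_{\m^\flat}(p_\mu,\D q_\nu)\big]\\
&+\frac1t\sum\big[B_{\m^\sharp}(Jp_\mu,q_\nu)-B_{\m^\sharp}(p_\mu,Jq_\nu)+iB_{(\nabla_\eta-\nabla_\zeta)\cdot\m^\sharp}(p_\mu,q_\nu)\big].
\end{aligned}
\end{equation}
Here the vector index of $\m^\sharp$ is contracted with that of $J$. We write the right side as $G_\lambda+G'_\lambda$, where
\[
G'_\lambda=t^{-1}\sum_\lh B_{\m^\sharp}(Jp_\mu,q_\nu).
\]

\begin{lemma}\label{lem:NF}
If $t\ge1$ and $N(t)\le1$, then
\begin{gather}
\norm{H_\lambda}_2\lesssim NEt^{-1}\lambda_+\we_y,\qquad\norm{H_\lambda}_\infty\lesssim N^2t^{-2}\lambda_+\wde_y,\label{eq:Hb}\\
\norm{G_\lambda}_2\lesssim NEt^{-2}(\lambda\wj_y+\lambda_+^2\we_y),\qquad\norm{G'_\lambda}_2\lesssim NEt^{-2}\lambda\wde_y,\label{eq:Gb}\\
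\norm{H_\lambda}_Z+t\norm{G_\lambda+G_\lambda'}_Z\lesssim E^2t^{-1/60}\lambda_+^3.\label{eq:Zb}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{eq:Hb} are a case of \eqref{eq:quad}. By Proposition \ref{prop:div} and \eqref{eq:symder}, each term of $H_\lambda$ and of $t(G_\lambda+G_\lambda')$ has the form
\begin{equation}\label{eq:form}
B_\fa(p_\mu^*,q_\nu)\quad\text{or}\quad B_\fa(p_\mu,q_\nu^*),\qquad\fa\in\Sy(\nu).
\end{equation}
So the high--high part of $G_\lambda$ is controlled by \eqref{eq:hh}. In its low--high part we put the first factor in $L^\infty$ and use \eqref{eq:Linf} and \eqref{eq:quad}. Each term is then bounded by
\[
NEt^{-2}\mu_+\wde_p(\mu)\,(\lambda\wj_q+\lambda_+^2\we_q),
\]
and we sum with \eqref{eq:W2}. In $G'_\lambda$ we put $q_\nu$ in $L^\infty$ and use $\sum_{\mu\le\lambda}\mu\wj_p(\mu)\lesssim\lambda_+^{a_p}$. This proves \eqref{eq:Gb}.

For \eqref{eq:Zb} we put the starred factor of \eqref{eq:form} in $L^2$ and the other one in $Y$. By \eqref{eq:Ydecay} we have $\norm{p_\mu}_Y\lesssim Et^{-1/60}\mu^{3/2}\wj_p(\mu)$, and likewise for $q_\nu$. Since $\mu\lesssim\nu$, each term has $Z$ norm at most a multiple of
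\[
E^2t^{-1/60}\,\nu^{3/2}\cdot\mu\wj_p(\mu)\cdot\nu\wj_q(\nu).
\]
By \eqref{eq:W1}, the frequency factors of the low--high terms sum to $O(\lambda^{5/2})$. Those of the high--high terms sum to at most a multiple of $\sum_\mu\mu_-^{5/2}\mu_+^{a_y-7/2}\lesssim1$.
\end{proof}

Let $\rho_y=\lambda\wj_y+\lambda_+^2\we_y+\lambda\wde_y$. Then $\rho_y\lesssim\lambda_+^3$ and $\sum_\lambda\rho_u(\lambda)<\infty$. Integrating \eqref{eq:NF} under the assumption \eqref{eq:BA}, we get
\begin{equation}\label{eq:incr}
\norm{f_\lambda^y(t)-f^y_\lambda(t')}_2\lesssim\eps_1T^{-1}\rho_y(\lambda)\sup_{[t,t']}E,\qquad1\le T\le t\le t'\le\min\{2T,T_*\}.
\end{equation}

\begin{corollary}\label{cor:star}
Assume \eqref{eq:BA}, and that $E(\tau)\le2\eps_1\ip\tau^\gamma$ for $\tau\le t$. Then $\norm{f^y_\lambda(t)}_*\lesssim\eps_1\bl^\kappa\wg_y$.
\end{corollary}

\begin{proof}
For $t\le\bl^K$, \eqref{eq:interp} gives the bound $\eps_1\bl^{K\gamma}\wg_y$. For later times we add the increments over dyadic intervals $[T,2T]$ with $T\ge\bl^K$. By \eqref{eq:interp} and \eqref{eq:incr}, such an increment has norm $\lesssim\eps_1(\lambda_+^3\wj_y)^{1/2}T^{\gamma-1/2}$. The sum is $\lesssim\eps_1(\lambda_+^3\bl^{-K/2}\wj_y)^{1/2}$, and $\lambda_+^3\bl^{-K/2}\le\we_y$.
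\end{proof}

\section{Propagating $Jy$ in $L^2$}\label{sec:J}

In this section we assume \eqref{eq:BA} and prove \eqref{eq:B1}.

\subsection{The corrected unknown}
For $y\in\Y$ we define
\[
V^y_\lambda=it\sum B_{\n^\flat}(p_\mu,q_\nu),\qquad W^y_\lambda=Jy_\lambda-V_\lambda^y.
\]
Lemma \ref{lem:basic}(a), applied to the symbols $\lambda\n^\flat$, gives
\begin{equation}\label{eq:V}
\lambda\norm{V^y_\lambda}_2\lesssim\eps_1E\,\we_y,\qquad\lambda\norm{V_\lambda^y}_\infty\lesssim\eps_1^2\ip t^{-1}\wde_y.
\end{equation}
For a low--high term, put $\n^*=\n^\I$ if $p=u$ and $s\le11/2$, and put $\n^*=\n^\sharp$ otherwise.

\begin{lemma}\label{lem:W}
With $R_\lambda^y=\sum_\lh B_{\n^*}(W^p_\mu,q_\nu)$ we have
\[
\norm{\T_\lambda W^y_\lambda-R_\lambda^y}_2\lesssim\eps_1E\ip t^{-1}\wj_y.
\]
\end{lemma}

\begin{proof}
Apply $J$ to the terms of Lemma \ref{lem:terms}. By \eqref{eq:id2}, \eqref{eq:div}, \eqref{eq:id1} and \eqref{eq:id3},
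\begin{equation}\label{eq:DW}
\begin{aligned}
\D W^y_\lambda=\sum\Big[&B_\m(p_\mu,Jq_\nu)+B_\fa(p_\mu,q_\nu)-itB_{\n^\flat}(\D p_\mu,q_\nu)-itB_{\n^\flat}(p_\mu,\D q_\nu)\\
&-B_{\n^\sharp}(p_\mu,Jq_\nu)+B_{\n^\sharp}(Jp_\mu,q_\nu)\Big],
\end{aligned}
\end{equation}
where $\fa=i\nabla_\zeta\m-i\n^\flat+i(\nabla_\eta-\nabla_\zeta)\cdot\n^\sharp$. Multiplied by $\lambda$, every high--high term has the form treated in \eqref{eq:hh}. These terms are therefore acceptable.

We turn to the low--high terms, for which $\fa\in\Sy(1)$. We begin with the first term in \eqref{eq:DW} in the case (T). For $p=u$ these terms add up to $-u_{\le\lambda/C_0}\cdot\nabla(W^y_\lambda+V^y_\lambda)$. The part with $W^y_\lambda$ belongs to $\T_\lambda$, and the part with $V^y_\lambda$ is acceptable by \eqref{eq:V}. For $p=Su$ they are bounded by $\eps_1E\ip t^{-1}\lambda\lambda_+^\theta\wj_u$, by \eqref{eq:W2}, and $\lambda\lambda_+^\theta\wj_u\le\wj_{Su}$.

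Next consider the first term in the case (R), and the second to fifth terms in both cases. We estimate them in $L^\infty\times L^2$, using \eqref{eq:Linf}, \eqref{eq:quad} and \eqref{eq:W1}. Each is bounded by
\[
\eps_1E\ip t^{-1}\mu_+\wde_p(\mu)\,\wj_q(\lambda),
\]
which is acceptable by \eqref{eq:W2}. By \eqref{eq:V}, the same bound holds for $B_{\n^*}(V_\mu^p,q_\nu)$.

It remains to treat $B_{\eta\n^\II}(Ju_\mu,q_\nu)=B_{\n^\II}(D\cdot Ju_\mu,q_\nu)$ when $s\le11/2$. Here $q=y$. Since $\eta\cdot v_1=0$, we have $D\cdot J=-i(x\cdot\nabla+3)$. As $Su\in\Y$, \eqref{eq:Scomm} and \eqref{eq:Linf} give
\[
\norm{D\cdot Ju_\mu}_\infty\lesssim\eps_1\ip t^{-1}\wde_{Su}(\mu).
\]
By \eqref{eq:W2} these terms sum to $O(\eps_1E\ip t^{-1}\lambda_+^\theta\we_y)$, which is acceptable by \eqref{eq:W1}.
\end{proof}

With the notation of \eqref{eq:energy}, let
\[
A(t)=\sup_{y\in\Y,\,\lambda}\Big(\frac{[y_\lambda]_{\lambda,t}}{\we_y(\lambda)}+\frac{[W^y_\lambda]_{\lambda,t}}{\wj_y(\lambda)}\Big).
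\]
This function is nondecreasing, and $A(0)=E(0)\lesssim\eps$. By \eqref{eq:energy} and \eqref{eq:V} we have $E\le A+C\eps_1E$, so $E\le2A$. Bernstein's inequality gives the rough bound
\begin{equation}\label{eq:rough}
\norm{R^y_\lambda}_2\lesssim E^2\sum_\lh\mu^{5/2}\wj_p(\mu)\we_q(\lambda)\lesssim E^2\wj_y.
\end{equation}
Since $E$ is locally bounded, Lemmas \ref{lem:basic}(b) and \ref{lem:W} show that $A$ is finite and continuous. We will prove that $A(t)\le C\eps\ip t^{C\eps_1}$. By a continuity argument, with $C_1$ large and $\eps$ small, it suffices to do so under the additional assumption
\begin{equation}\label{eq:BA2}
A(t)\le\eps_1\ip t^\gamma\qquad\text{for }0\le t\le T_*.
\end{equation}
From now on we fix $I_*=[T,T']$ with $1\le T\le T'\le\min\{2T,T_*\}$.

\subsection{Short time intervals}
Let $p\in\Y$. Since $\norm{u_{\le\mu/C_0}}_\infty\lesssim T^{-1}$ on $I_*$, we have
\[
\norm{\D W^p_\mu}_{L^1(I_*;L^2)}\lesssim\mu_+A(T')\wj_p(\mu).
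\]
We can therefore partition $I_*$ into a family $\mathcal I_{p,\mu}$ of $O(\mu_+)$ intervals $I$ such that
\begin{equation}\label{eq:slice}
|I|\le T/\mu_+,\qquad\norm{W^p_\mu}_{L^\infty(I;L^2)}+\norm{\D W^p_\mu}_{L^1(I;L^2)}\lesssim A(T')\wj_p(\mu).
\end{equation}
By Duhamel's formula and Minkowski's inequality, $W^p_\mu$ obeys on each $I$ the space-time estimates of a free wave of norm $A(T')\wj_p(\mu)$. In particular, \eqref{eq:Str} gives
\begin{equation}\label{eq:StrW}
\norm{W_\mu^p}_{L^2(I;L^\infty)}\lesssim T^\gamma A(T')\mu^{3/2}\wj_p(\mu).
\end{equation}
Summing the squares over $I$, and using \eqref{eq:V} and \eqref{eq:BA2}, we get
\begin{equation}\label{eq:StrJ}
\mu\norm{Jp_\mu}_{L^2(I_*;L^\infty)}\lesssim\eps_1T^{2\gamma}\mu_+^{1/2}\wde_p(\mu).
\end{equation}
This implies that the profiles are H\"older continuous in time.

\begin{lemma}\label{lem:Holder}
For $y\in\Y$ and $t,t'\in I_*$,
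\[
\norm{f^y_\lambda(t)-f^y_\lambda(t')}_2\lesssim\eps_1T^{3\gamma}\,\frac{\lambda_+|t-t'|^{1/2}}{T}\,\wg_y.
\]
\end{lemma}

\begin{proof}
Put $\ell=|t-t'|$ and $z=\lambda_+\ell^{1/2}/T$. Note that $E\lesssim\eps_1T^\gamma$ on $I_*$, and that
\[
\we_y\le\lambda_+^{-\theta/2}\wg_y,\qquad\lambda\wj_y\le\lambda_+^{1+\theta/2}\wg_y.
\]
If $\ell\le1$, the claim follows by integrating the bound \eqref{eq:quad} for $\D y_\lambda$. If $z\ge\lambda_+^{-\theta/2}$, it follows from $\norm{f^y_\lambda}_2\le E\we_y$.

In the remaining case we integrate \eqref{eq:NF}. By \eqref{eq:Hb} and $\ell\ge1$, the boundary terms are $O(\eps_1T^\gamma z\wg_y)$. By \eqref{eq:Gb}, the integral of $G_\lambda$ is at most a multiple of
\[
\eps_1T^\gamma\ell\,T^{-2}\lambda_+^{2+\theta/2}\wg_y=\eps_1T^\gamma z^2\lambda_+^{\theta/2}\wg_y\le\eps_1T^\gamma z\wg_y.
\]
By \eqref{eq:StrJ} and \eqref{eq:W2}, the integral of $G'_\lambda$ is at most a multiple of
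\[
\frac{\lambda\ell^{1/2}}T\sum_\lh\mu\norm{Jp_\mu}_{L^2(I_*;L^\infty)}\cdot\eps_1T^\gamma\we_q\lesssim\eps_1^2T^{3\gamma}z\we_y.\qedhere
\]
\end{proof}

\subsection{The main low--high estimate}
\begin{lemma}\label{lem:key}
Let $p,q\in\Y$ and $\nu\sim\lambda$. Let $\fa\in\Sy(1)$ be a low--high symbol supported in $\Gamma_\I$ or in $\Gamma_\II$. Then
\[
\norm{B_\fa(W^p_\mu,q_\nu)}_{L^1(I_*;L^2)}\lesssim\eps_1A(T')\cdot\mu\mu_+^{1/2}\wj_p(\mu)\cdot\lambda_+\bl^\kappa\wg_q(\lambda).
\]
\end{lemma}

\begin{proof}
For each $I\in\mathcal I_{p,\mu}$ we pick $t_I\in I$ and write, for $t\in I$,
\[
q_\nu(t)=e^{it\omega(D)}f^q_\nu(t_I)+e^{it\omega(D)}\big(f^q_\nu(t)-f^q_\nu(t_I)\big).
\]
Note that $\sum_I|I|^{1/2}\lesssim(\mu_+T)^{1/2}$. We treat the first part with the Cauchy--Schwarz inequality in time, Proposition \ref{prop:bil}, \eqref{eq:slice} and Corollary \ref{cor:star}. It contributes at most a multiple of
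\[
\sum_I|I|^{1/2}\cdot\mu\lambda T^{-1/2}\cdot A(T')\wj_p(\mu)\cdot\eps_1\bl^\kappa\wg_q,
\]
which is acceptable. By \eqref{eq:StrW}, the second part contributes at most a multiple of
\[
A(T')\mu^{3/2}\wj_p(\mu)\,\Sigma,\qquad\Sigma:=T^\gamma\sum_I|I|^{1/2}\sup_{t\in I}\norm{f^q_\nu(t)-f^q_\nu(t_I)}_2.
\]
If $T\le\bl^K$, then Lemma \ref{lem:Holder} and $\sum_I|I|\le T$ give
\[
\Sigma\lesssim\eps_1T^{4\gamma}\lambda_+\wg_q\le\eps_1\bl^\kappa\lambda_+\wg_q.
\]
If $T\ge\bl^K$, we use \eqref{eq:incr} instead. Since $\wg_q\ge\lambda_+^{-s}$ and $K/4\ge s+3$,
\[
\mu^{1/2}\Sigma\lesssim\eps_1\mu_+^{1/2}\lambda_+^{7/2}T^{2\gamma-1/2}\le\eps_1\mu_+^{1/2}\lambda_+\wg_q.
\]
In both cases the claim follows.
\end{proof}

\subsection{Proof of \eqref{eq:B1}}
We claim that
\begin{equation}\label{eq:R}
\norm{R_\lambda^y}_{L^1(I_*;L^2)}\lesssim\eps_1A(T')\wj_y.
\end{equation}
We apply Lemma \ref{lem:key} to $\n^\I\in\Sy(\mu^2/\lambda)$ and to $\eta\n^\II\in\Sy(\mu)$, and omit the common factor $\eps_1A(T')$. For $\lambda\le1$ the sum over $\mu$ is $\lesssim\lambda^{-\kappa}\sum_{\mu\le\lambda}\mu^{3/2}\lesssim\wj_y$. Now let $\lambda\ge1$. The terms with $\n^\I$ give
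\[
\lambda^\kappa\wg_q\sum_{\mu\le\lambda}\mu_-^{5/2}\mu_+^{a_p-\delta}\lesssim\lambda^{a_p+\kappa}\wg_q=\lambda^{\kappa-\theta/2}\wj_y.
\]
The terms with $\eta\n^\II$ give
\[
\lambda^{1+\kappa}\wg_q\sum_{\mu\le\lambda}\mu_-^{3/2}\mu_+^{a_p-1-\delta}\lesssim
\begin{cases}\lambda^{\kappa-\theta/2}\wj_y,&p=Su,\\ \lambda^{1+\kappa-\theta/2}\wj_y,&p=u.\end{cases}
\]
By the definition of $\n^*$, the last case occurs only when $s>11/2$. With our choice of $\kappa$, none of these exponents is positive, and \eqref{eq:R} follows.

Lemma \ref{lem:basic}(b), Lemma \ref{lem:W} and \eqref{eq:R} now give $A(T')\le A(T)+C\eps_1A(T')$. For $t\le1$, \eqref{eq:rough} gives $A(t)\le A(0)+C\eps_1A(t)$ in the same way. Iterating over dyadic intervals, we obtain $A(t)\lesssim\eps\ip t^{C\eps_1}$. Since $E\le2A$, this proves \eqref{eq:B1}.\qed

\section{Recovering the Sharp Decay}\label{sec:recover}

We prove \eqref{eq:B2}. By \eqref{eq:B1} we know that $E(t)\lesssim\eps\ip t^\gamma$. Fix $y\in\Y$ and $\lambda$, and put $T_0=\bl^K$.

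\smallskip
\emph{Times $t\le2T_0$.} Lemma \ref{lem:weights} and \eqref{eq:Linf} give $w_0(t)\lesssim\eps\ip t^{\sigma+1}$. Recall that $\sigma>1$, and that $\sigma>2$ if $Su\in\Y$. The weighted $L^1$ norms of the kernel of $e^{-it\omega(D)}\widetilde P_\lambda$ grow at most polynomially in $t$ and $\bl$. So by \eqref{eq:Scomm} there is $\beta>0$ such that
\[
\norm{|x|^{1+\beta}f^y_\lambda(t)}_2\lesssim\eps(\bl\ip t)^C.
\]
A function $F$ supported in $|x|\le r$ satisfies $\norm F_Z\lesssim r\norm F_2$. We split $f^y_\lambda$ over the ball $|x|\le1/\lambda$ and the dyadic shells $|x|\sim r$ outside it. Each piece has $Z$ norm $O(E\wj_y)$. A shell also has $Z$ norm $O(\eps r^{-\beta}(\bl\ip t)^C)$. Using the second bound once $r$ exceeds a large power of $2\bl\ip t$, we find
\begin{equation}\label{eq:Zprofile}
\norm{f^y_\lambda(t)}_Z\lesssim\eps\ip t^\gamma\log(2\bl\ip t)\,\wj_y\lesssim\eps\bl^\kappa\wj_y,\qquad t\le2T_0.
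\end{equation}
For these times, \eqref{eq:disp} yields $\lambda^{1/2}\norm{y_\lambda(t)}_M\lesssim\eps\ip t^{-1}\wde_y$.

\smallskip
\emph{Times $t\ge2T_0$.} Integrating \eqref{eq:NF} from $T_0$ gives
\[
y_\lambda(t)=e^{it\omega(D)}f^y_\lambda(T_0)+H_\lambda(t)-e^{i(t-T_0)\omega(D)}H_\lambda(T_0)+\int_{T_0}^te^{i(t-\tau)\omega(D)}(G_\lambda+G'_\lambda)(\tau)\,d\tau.
\]
The first term is estimated as before, by \eqref{eq:disp} and \eqref{eq:Zprofile}. For the second, \eqref{eq:Hb} gives
\[
\norm{H_\lambda(t)}_M\lesssim\norm{H_\lambda(t)}_2^{1/3}\norm{H_\lambda(t)}_\infty^{2/3}\lesssim\eps_1^2\lambda_+^3t^{-3/2}.
\]
By \eqref{eq:disp} and \eqref{eq:Zb}, and since $2\gamma-\frac1{60}\le-\frac1{65}$, the last two terms have $M$ norm at most a multiple of
\[
\eps^2\lambda_+^5\Big(t^{-1}T_0^{-1/65}+\int_{T_0}^t\ip{t-\tau}^{-1}\tau^{-1-1/65}d\tau\Big)\lesssim\eps^2\lambda_+^5\,t^{-1}T_0^{-1/70}.
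\]
Because $K\ge490$, we have $\lambda_+^5T_0^{-1/70}\le\bl^{-2}\le\lambda^{-1/2}\wde_y$.

We conclude that $N(t)\le C(\eps+\eps_1^2)$. Taking $C_1\ge4C$ and then $\eps$ small gives \eqref{eq:B2}. This completes the proof of Theorem \ref{thm:boot}.\qed

\section{Optimality of the Range}

We prove Theorem \ref{thm:sharp}. Fix a divergence free $\phi\in C_c^\infty$ and a time $t$. For small $\epsilon$, the solution with data $\epsilon\phi$ exists up to time $t$ and equals $\epsilon e^{tL}\phi+O(\epsilon^2)$ in $H^3$. It is therefore enough to disprove the linear estimate
\begin{equation}\label{eq:false}
\sup_{t>0}t\norm{\nabla e^{tL}\phi}_\infty\lesssim\norm\phi_X.
\end{equation}
We will use the formula
\[
\widehat{e^{tL}\phi}=\cos(t\Lambda)\hat\phi-\sin(t\Lambda)\frac{\xi}{|\xi|}\times\hat\phi.
\]
Choose a radial $\alpha\in C_c^\infty(\R^2)$ and $\beta\in C_c^\infty(\R)$, both supported within distance $1/2$ of the origin, with $\int\alpha=1$ and $\beta^{(4)}(0)=1$. Let $\lambda\to\infty$ and $R=\lambda^{s/\sigma}$.

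\smallskip
\emph{The general case.} Let
\[
\psi=\lambda^{-4}R^{-2}\alpha(x_\h/R)\beta(\lambda x_3),\qquad\phi^\lambda=(-\partial_3\psi,0,\partial_1\psi).
\]
Then $\norm{\phi^\lambda}_2\lesssim\lambda^{-7/2}R^{-1}\to0$ and $\norm{\phi^\lambda}_X\lesssim\lambda^{s-7/2-s/\sigma}\le1$. Hence $\phi^\lambda$ tends weakly to zero in the Hilbert space $X$.

The first component of $\xi\times\hat\phi^\lambda$ is $i\xi_1\xi_2\hat\psi$, which is odd in $\xi_1$. In spherical coordinates we therefore find
\[
\partial_3(e^{tL}\phi^\lambda)_1(0)=\frac1{(2\pi)^2}\int_{-1}^1\cos(t\tau)\,\mathcal H(\tau)\,d\tau,\qquad\mathcal H(\tau)=\tau^2\int_0^\infty\rho^4\hat\psi\big(\rho\sqrt{1-\tau^2},0,\rho\tau\big)\,d\rho.
\]
The function $\mathcal H$ is smooth on $[-1,1]$, because $\hat\alpha$ is a smooth function of $|\xi_\h|^2$. Moreover,
\[
\mathcal H(1)+\mathcal H(-1)=\int_\R\xi_3^4\,\hat\psi(0,0,\xi_3)\,d\xi_3=2\pi\int_{\R^2}\partial_3^4\psi(x_\h,0)\,dx_\h=2\pi.
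\]
Integration by parts gives $\partial_3(e^{tL}\phi^\lambda)_1(0)=\frac{\sin t}{2\pi t}+O_\lambda(t^{-2})$. Let $t_n=2\pi n+\pi/2$. On the span of the $\phi^\lambda$, the linear functional
\[
\phi\mapsto\lim_{n\to\infty}2\pi t_n\,\partial_3(e^{t_nL}\phi)_1(0)
\]
is well defined, and it equals $1$ at every $\phi^\lambda$. If \eqref{eq:false} held, this functional would extend to a bounded functional on $X$. That contradicts the weak convergence.

\smallskip
\emph{Axisymmetric data.} Assume $\frac7{2s}+\frac1\sigma>1$, and take the pure swirl
\[
\phi=\lambda^{-1}\beta(\lambda x_3)\,(-\partial_2\alpha,\partial_1\alpha,0)(x_\h/R).
\]
Then $\norm{\nabla\phi}_\infty\gtrsim1$ and $\norm\phi_X\lesssim\lambda^{s-3/2}R$. For $t\in2\pi\mathbb N$ we have $|e^{\pm it\Lambda}-1|\le\min\{2,t|\xi_\h|^2/\xi_3^2\}$. If in addition $t\le c(\lambda R)^2$, a change of variables gives
\[
\norm{\nabla(e^{tL}\phi-\phi)}_\infty\lesssim\int\min\{2,c|\xi_\h|^2/\xi_3^2\}\,|\xi|^2|\hat\alpha(\xi_\h)\hat\beta(\xi_3)|\,d\xi.
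\]
The right side is independent of $\lambda$ and tends to zero with $c$. So there is a time $t\sim(\lambda R)^2$ at which $\norm{\nabla e^{tL}\phi}_\infty\gtrsim1$. At this time
\[
\frac{t\norm{\nabla e^{tL}\phi}_\infty}{\norm\phi_X}\gtrsim\lambda^{7/2+s/\sigma-s}\longrightarrow\infty.
\]
Thus \eqref{eq:false} fails for axisymmetric data as well.\qed

\end{document}
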